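\documentclass[a4paper,12pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem*{thm}{Theorem}
\newtheorem*{prop}{Proposition}
\newtheorem*{lem}{Lemma}
\newcommand{\A}{\mathbb A}
\newcommand{\Hy}{\mathbb H}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{A local-global principle for automorphic periods\\ beyond the Gross--Prasad case}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section*{Introduction}

Let $F$ be a number field, with adele ring $\A$. For an algebraic group $G$ over $F$, put $[G]=G(F)\backslash G(\A)$. Let $H\subset G$ be connected reductive groups over $F$ with anisotropic centres, and let $\pi$ and $\sigma$ be irreducible spaces of cusp forms on $[G]$ and $[H]$. Their period is the sesquilinear form
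$$\mathcal P(f,f')=\int_{[H]}f(h)\overline{f'(h)}\,dh,\qquad f\in\pi,\ f'\in\sigma .$$
Following Ichino and Ikeda [II], the local period at a place $v$ is the integral
$$\mathcal P_v(x,y)=\int_{H(F_v)}\la\pi_v(h)x,x\ra\,\overline{\la\sigma_v(h)y,y\ra}\,dh,$$
where $x$ and $y$ are smooth vectors. The automorphic branching problem is to decide when $\mathcal P\neq0$.

We recall the Gross--Prasad case. Let $E/F$ be a quadratic extension, $V$ a Hermitian space over $E$, and $W$ a non-degenerate hyperplane. Take $G=U(V)$, $H=U(W)$, and suppose that $\pi$ and $\sigma$ have generic parameters. The local multiplicities are at most one and are given by root numbers. The orthogonal prototype of this statement is the theorem of M\oe glin and Waldspurger [MW]. When all local multiplicities are non-zero, one global obstruction remains: $\mathcal P\neq0$ if and only if a central $L$-value is non-zero ([BPLZZ], [BPCZ]).

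For most pairs $H\subset G$ the local multiplicities are infinite, and no Euler product for $\mathcal P$ is expected. The general non-vanishing theorems let one of the representations vary. The method of Burger and Sarnak produces some $\sigma$ for a given $\pi$ ([BS], [P]), and Poincar\'e series produce some $\pi$ for a given $\sigma$ ([SV] 16.3). In this article both representations are prescribed. We show that there is no global obstruction as soon as two unitary groups, far enough apart, can be inserted between $H$ and $G$.

Suppose given a quadratic extension $E/F$, a Hermitian space $V$ over $E$, a non-degenerate subspace $W$, and closed embeddings
$$H\subset U(W)\subset U(V)\subset G .$$
We make the following hypotheses.

(H1) $\dim V-\dim W\geq2$ if $V$ is anisotropic, and $\dim V-\dim W\geq4$ otherwise.

(H2) For every $v$, the representation $\sigma_v$ is tempered, and so is the restriction of $\pi_v$ to $U(V)(F_v)$.

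(H3) We have $\pi\otimes\chi\not\simeq\pi$ for every non-trivial automorphic character $\chi$ of $G(\A)$ which is trivial on $U(V)(\A)$.

Here an automorphic character is one that is trivial on $G(F)$ and on the image of $G_{sc}(\A)$. So (H3) is empty if $G$ is simply connected, or if $G$ is the unitary group of a space containing $V$. The condition on $\pi$ in (H2) holds when $\pi$ is tempered. Under (H1) and (H2) the local periods converge absolutely (1.5). The following theorem is proved in section 3.

\begin{thm}
Assume (H1), (H2) and (H3).

(i) If $\mathcal P_v\neq0$ at every place $v$ which does not split in $E$, then $\mathcal P\neq0$.

(ii) Suppose that $H(F_v)$ is compact at these places, for instance that $H=U(1)^k$. Then $\mathcal P\neq0$ if and only if $\sigma_v$ occurs in $\pi_v$ at each of them.
\end{thm}

The proof uses the local condition at only finitely many places. Apart from the chain of embeddings, nothing is assumed on the types of $G$ and $H$. The theorem applies, for example, to block diagonal subgroups $U(W_1)\times\dots\times U(W_r)$ of a unitary group, to orthogonal and exceptional subgroups of $U(W)$, to cusp forms on $G=Sp(2\dim V)$, and, with $G=U(V)\times U(V)$, to the triple products $\int_{[U(W)]}f_1f_2\overline{f_3}$. The Gross--Prasad case shows that the bound $2$ in (H1) cannot be lowered. We do not prove the converse of (i) for general $H$. Nor do we treat the standard embedding $SO(m)\subset SO(n)$, which in general does not factor through a unitary group.

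We use the endoscopic classification for unitary groups ([Mo], [KMSW], completed by [AGIKMS] and [HD]) and the local and global Gan--Gross--Prasad theorems for these groups. The statements needed are recalled in 1.2, 1.3, 2.1 and 2.7.

The proof has three steps. In section 1, the methods of [BS] and [SV] replace $\pi$ and $\sigma$ by cusp forms on two unitary groups, of ranks $n+1$ and $n-1$. These new forms are not known to be tempered. The local conditions pass to them because multiplicities are constant on families of standard modules, which is proposition 1.3 of [MW]. It remains to find one representation of a unitary group of rank $n$ which has a non-zero Gross--Prasad period with both forms. This asks for the simultaneous non-vanishing of two central values. In section 2 we add the two parameters, and obtain a cuspidal representation $\Pi$ of a unitary group of rank $2n$. A density argument produces a generic constituent of $\Pi$ on a subgroup of corank at most one. A Fourier expansion along two chains of root subgroups then lowers the rank of this constituent to at most $n$. The last step applies the global Gan--Gross--Prasad theorem twice.

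Deducing the non-vanishing of central values from Fourier coefficients of a well chosen member of a global packet is an idea of Jiang and Zhang [JZ]. In corank one, the method of Burger and Sarnak was used for that purpose in [Z] and [BPLZZ]. The exchange of roots in 2.4 is the technique of Ginzburg, Rallis and Soudry [GRS]. For general linear groups, the same product of two central values was studied by spectral reciprocity in [JN] and [Mi], and [JN] proves a simultaneous non-vanishing theorem for it.

\section{Multiplicities and approximation}

\subsection{Notation}

A place of $F$ is called split or non-split according to its behaviour in $E$. We write $\omega_{E/F}$ for the quadratic character of $E/F$, $\la\lambda\ra$ for the Hermitian line defined by $\lambda\in F^\times$, and $\Hy$ for the hyperbolic plane. We write $\bar\rho$ for the complex conjugate of a representation $\rho$, and $\xi^*$ for the conjugate dual of a character $\xi$. Fix non-trivial characters $\psi$ of $\A/F$ and $\psi^E$ of $\A_E/(E+\A)$, and put $\psi_E=\psi\circ\tr_{E/F}$. At archimedean places, multiplicities refer to continuous forms on smooth vectors.

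The restriction of a cusp form to a reductive subgroup is rapidly decreasing. Let $H\subset M$ be reductive groups, $f'$ a cusp form on $[H]$, and $\Phi\in C_c^\infty(M(\A))$. The Poincar\'e series
$$P_{\Phi,f'}(g)=\int_{[H]}\sum_{\gamma\in M(F)}\Phi(y^{-1}\gamma g)f'(y)\,dy$$
is rapidly decreasing on $[M]$. An $M(\A)$-invariant space of smooth functions of moderate growth has a non-zero period against $\sigma$ if and only if it is not orthogonal to all the $P_{\Phi,f'}$, $f'\in\sigma$.

\subsection{Parameters}

A generic parameter of dimension $d$ is an isobaric sum, on $GL(d,\A_E)$, of distinct conjugate self-dual cuspidal representations of sign $(-1)^{d-1}$.

Let $v$ be non-split. A local parameter $\varphi$ of dimension $d$ will mean a conjugate self-dual representation of the Weil--Deligne group of $E_v$, of sign $(-1)^{d-1}$, whose exponents have absolute value less than $1/2$. Such a parameter is generic in the sense of [MW]. Let $A_\varphi$ be the vector space over $\mathbb Z/2\mathbb Z$ whose basis is the set of distinct irreducible summands of $\varphi$ that are conjugate self-dual of the same sign as $\varphi$. An element $a\in A_\varphi$ defines a subrepresentation $\varphi^a$. The characters of $A_\varphi$ parametrize the representations with parameter $\varphi$ of the unitary groups of all Hermitian (or all skew-Hermitian) spaces of dimension $d$. We call the character $\eta(\rho)$ attached to $\rho$ its label. It determines the space. Labels are normalized by global Whittaker data, chosen compatibly with the addition of hyperbolic planes. For $c\in F^\times$, put
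$$\eta_c(a)=\omega_{E/F,v}(c)^{\dim\varphi^a}.$$
Multiplying the form by $c$ multiplies all labels by $\eta_c$. The generic members of the packet have labels of the form $\eta_c$. Outside a finite set of places, which does not depend on the representation, unramified representations have trivial label.

We use the following results of [Mo] and [KMSW].

(1) Let $\varphi$ be a generic parameter. Choose members $\rho_v$ of its local packets, almost all unramified. Then $\otimes\rho_v$ occurs in the discrete spectrum if and only if $\prod_v\eta(\rho_v)$ is trivial on every cuspidal summand of $\varphi$. In this case it is cuspidal and has multiplicity one.

(2) A cuspidal representation which is generic at one finite split place has a generic parameter.

(3) A non-split component of a cuspidal representation with generic parameter is an irreducible induced representation
$$I(\nu)=\delta_1|.|_E^{\nu_1}\times\dots\times\delta_t|.|_E^{\nu_t}\times\rho_0,\qquad \Re\nu_1\geq\dots\geq\Re\nu_t\geq0 .$$
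The $\delta_i$ are unitary discrete series, and $\rho_0$ is tempered of good parity. Moreover $\Re\nu_1\leq\frac12-\frac1{d^2+1}$, by [MS].

(4) A cuspidal representation with generic parameter which is generic everywhere, for a global Whittaker datum, has a non-zero Whittaker coefficient. This follows from (1) and the descent of [GRS].

Multiplicity one has the following consequence.

(5) Let $\rho$ be a cuspidal representation of a unitary group $L$, with generic parameter. If two invariant subspaces of $L^2([L])$ are not orthogonal to $\rho$, then they are not orthogonal to each other.

Indeed, both closures contain $\rho$. Taking for one subspace the Poincar\'e series of a Whittaker character, we see that a rapidly decreasing function which is not orthogonal to a globally generic cuspidal representation has a non-zero Whittaker function.

\subsection{Local multiplicities}

Let $v$ be non-split, and let $Z\simeq Z'\oplus\la\lambda\ra\oplus\Hy^r$ be Hermitian spaces over $E_v$. For representations $\rho$ of $U(Z)$ and $\tau$ of $U(Z')$, let $m(\rho,\tau)=m(\tau,\rho)$ be the dimension of the space of Bessel functionals on $\rho\otimes\tau$. For $r=0$ these are the $U(Z')$-invariant bilinear forms.

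(1) Let $I(\nu)$ and $I'(\nu')$ be induced representations as in 1.2(3), possibly reducible and with no upper bound on the exponents. Then $m(I(\nu),I'(\nu'))=m(\rho_0,\rho'_0)$.

For orthogonal groups this is [MW] proposition 1.3. For unitary groups see [GI], [C] and the last section of [CJLZ].

For conjugate self-dual $\varphi$ and $\varphi'$ of opposite signs, define a character of $A_\varphi$ by
$$\chi(\varphi,\varphi')(a)=\epsilon(1/2,\varphi^a\otimes\varphi',\psi^E).$$
It is multiplicative in $\varphi'$, and trivial for $\varphi'=\xi\oplus\xi^*$. The local Gan--Gross--Prasad theorem reads as follows ([GGP] section 17, [BP1], [GI], [X1], [X2], [C]).

(2) Fix $\lambda\in F^\times$ and local parameters $\varphi$, $\varphi'$ of dimensions $d>d'$ of opposite parities. Among the pairs $(\rho,\tau)$ with these parameters, on spaces such that $Z\simeq Z'\oplus\la\lambda\ra\oplus\Hy^r$, exactly one satisfies $m(\rho,\tau)\neq0$. Its labels are
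$$\eta(\rho)=\chi(\varphi,\varphi')\,\eta_{\kappa\lambda},\qquad\eta(\tau)=\chi(\varphi',\varphi)\,\eta_{\kappa'\lambda}.$$
The constants $\kappa,\kappa'\in F^\times$ depend only on the normalizations and on the parity of $d$.

The values of the constants will play no role. The dependence on $\lambda$ follows from the case $\lambda=1$ by scaling the forms.

(3) The same statement holds for Fourier--Jacobi functionals on skew-Hermitian spaces $Z\simeq Z'\oplus\Hy^r$ of even dimensions. The Weil representation is then attached to $x\mapsto\psi(\lambda x)$ and to a character $\mu$ extending $\omega_{E/F}$, and $\rho$ has parameter $\varphi\otimes\mu$.

\subsection{Linked representations}

Let $W\subset V$ be Hermitian spaces of dimensions $n-1$ and $n+1$, with $n\geq2$. Fix an intermediate space $V'$, so that
$$V=V'\oplus\la\lambda_1\ra,\qquad V'=W\oplus\la\lambda_2\ra .$$
Put $L=U(V)$, $L'=U(V')$, $M=U(W)$. Let $v$ be non-split, and let $\rho_+$ and $\rho_-$ be representations of $L(F_v)$ and $M(F_v)$ with local parameters $\varphi_+$ and $\varphi_-$. We say that they are linked if there is an irreducible tempered representation $\tau$ of $L'(F_v)$ such that
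$$m(\rho_+,\tau)\,m(\tau,\rho_-)\neq0 .$$
By 1.3(2), there are constants $\kappa_1,\kappa_2,\kappa_3\in F^\times$ such that a representation with this property exists in the packet of $\varphi'$ if and only if
$$\begin{gathered}\eta(\rho_+)=\chi(\varphi_+,\varphi')\,\eta_{\kappa_1\lambda_1},\qquad\eta(\rho_-)=\chi(\varphi_-,\varphi')\,\eta_{\kappa_2\lambda_2},\\ \chi(\varphi',\varphi_+\oplus\varphi_-)=\eta_{\kappa_3\lambda_1\lambda_2}.\end{gathered}\eqno(1)$$
The last equation says that the two labels prescribed for $\tau$ coincide.

(2) Outside a finite set of places depending only on the spaces, any two unramified $\rho_+$ and $\rho_-$ are linked.

Indeed, take $\varphi'$ unramified and tempered. All the characters in (1) are then trivial.

\subsection{Local periods}

We keep the notation of 1.4 and suppose that $H\subset M\subset L\subset G$. Fix a place $v$ and identify groups with their $F_v$-points. Let $\Xi^L$ be the Harish-Chandra function of $L$. Smooth coefficients of tempered representations are dominated by $\Xi^L$ ([CHH]). Comparing modulus characters gives $\epsilon>0$ such that $\Xi^L\ll\Xi^{L'}\|.\|^{-\epsilon}$ on $L'$, and likewise for $M\subset L'$ (cf. [BP2] 6.5). Since tempered representations restrict to tempered representations, we also have $\Xi^M\ll\Xi^H$ on $H$. Hence $\Xi^L\Xi^H$ is integrable on $H$, and $\mathcal P_v$ converges under (H2).

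\begin{lem}
Assume (H2). Let $v$ be non-split and suppose $\mathcal P_v\neq0$. Then there are linked irreducible tempered representations $\rho_+$ and $\rho_-$ such that $\rho_+$ is weakly contained in $\pi_v|_L$ and $\rho_-$ is weakly contained in the unitarily induced representation $\Ind_H^M\sigma_v$.
\end{lem}

\begin{proof}
Choose $x$ and $y$ with $\mathcal P_v(x,y)\neq0$. By continuity we may take $x$ finite under a maximal compact subgroup of $L$. Decompose $\pi_v|_L$ as a direct integral of irreducible representations, with $x=\int x_\rho\,d\rho$. By [CHH], $|\la\rho(g)x_\rho,x_\rho\ra|\leq c\|x_\rho\|^2\,\Xi^L(g)$ with $c$ independent of $\rho$. Fubini's theorem gives a representation $\rho_+$ in the support, and a smooth vector $x_+$, such that
$$\int_H\la\rho_+(h)x_+,x_+\ra\,\overline{\la\sigma_v(h)y,y\ra}\,dh\neq0 .\eqno(1)$$

The function $\Psi(g)=\overline{\la\rho_+(g)x_+,x_+\ra}$ belongs to the Harish-Chandra Schwartz algebra of $M$. It therefore acts on the tempered representation $\Ind_H^M\sigma_v$. For $\Phi\in C_c^\infty(M)$, define a vector of that representation by
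$$y_\Phi(g)=\int_H\Phi(hg)\,\sigma_v(h)^{-1}y\,dh .\eqno(2)$$
When $\Phi$ runs through an approximate identity, $\la\Psi y_\Phi,y_\Phi\ra$ tends to the conjugate of (1). So $\rho_-(\Psi)\neq0$ for some irreducible $\rho_-$ in the support of $\Ind_H^M\sigma_v$. This means that the local period of $\rho_+$ and $\rho_-$ over $M$ is non-zero.

Finally, apply the first argument to the restriction of $\rho_+$ to $L'$. For $\tau$ in a set of positive measure, the local period of $\tau$ and $\rho_-$ is non-zero, and so $m(\bar\tau,\rho_-)\neq0$. The decomposition is pointwise defined on smooth vectors ([B]), so $m(\rho_+,\bar\tau)\neq0$ for almost all $\tau$.
\end{proof}

\subsection{Passage to the limit}

\begin{lem}
Let $v$ be non-split. Let $\rho^{(i)}$ be a sequence of $v$-components of cuspidal representations of a unitary group, with generic parameters, which converges in the unitary dual to a tempered representation $\rho$. Let $\tau$ be a tempered representation with $m(\rho,\tau)\neq0$. Then $m(\rho^{(i)},\tau)\neq0$ for all large $i$.
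\end{lem}

The bound in 1.2(3) is used here as in the appendix of [ILM].

\begin{proof}
It suffices to prove this for a subsequence of any given subsequence. For large $i$ the $\rho^{(i)}$ contain a fixed type for a maximal compact subgroup, and their infinitesimal characters converge. Write them as in 1.2(3). After extraction, the $\delta_k$ and $\rho_0$ are fixed and $\rho^{(i)}=I(\nu^{(i)})$, with $\nu^{(i)}\to\nu$.

We claim that $\rho$ is a subquotient of $I(\nu)$. Otherwise there is a test function $\Phi$ which kills all constituents of $I(\nu)$, but not $\rho$. This contradicts
$$\|\rho(\Phi)\|^2\leq\liminf_i\ \tr\rho^{(i)}(\Phi^*\Phi)=\tr I(\nu)(\Phi^*\Phi).$$

The exponents in the cuspidal support of a tempered representation are half-integers ([M]). At a real place the same holds for the real parts of the coordinates of the infinitesimal character. Hence $\Re\nu_k\in\frac12\mathbb Z$, and the bound in 1.2(3) forces $\Re\nu=0$. So $I(\nu)$ is unitary, $\rho$ is a direct summand of it, and $m(I(\nu),\tau)\neq0$. By 1.3(1), $m(I(\nu^{(i)}),\tau)\neq0$.
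\end{proof}

\subsection{Restriction}

Let $S$ be a finite set of places containing the archimedean ones. Suppose that, for $v\notin S$, the representation $\pi_v$ has a vector fixed by a hyperspecial subgroup $K_v$ containing $L(\mathcal O_v)$, and that $\sigma_v$ has a vector fixed by $H(F_v)\cap M(\mathcal O_v)$. Choose a split place $w\notin S$ at which $G$ is split. Let $\mathcal R\subset L^2([L])$ be the closed span of the restrictions of those $f\in\pi$ which are fixed by $K_v$ for all $v\notin S\cup\{w\}$.

\begin{lem}
Under (H3), the restriction of $\pi_S$ to $L(F_S)$ is weakly contained in $\mathcal R$.
\end{lem}

\begin{proof}
This is the argument of [BS]. Give $[G]$ and $[L]$ volume one. Let $f\in\pi$ be fixed by all $K_v$, $v\notin S$. For $h\in L(F_S)$ put $\Psi(x)=f(xh)\overline{f(x)}$. Choose $a_i$ in the image of $G_{sc}(F_w)$, tending to infinity in every simple factor, and let $m_i$ be the bi-invariant probability measure on $K_wa_iK_w$.

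By the Howe--Moore theorem and strong approximation, the functions $\int\Psi(xg)\,dm_i(g)$ converge in $L^2([G])$ to $\sum_\chi\la\Psi,\chi\ra\chi$, where $\chi$ runs over the automorphic characters. They are uniformly bounded and equicontinuous, so they also converge pointwise. Integrate over $[L]$. Only characters trivial on $L(\A)$ contribute, and by (H3) only $\chi=1$ does. Thus
$$\lim_i\int\!\!\int_{[L]}f(xhg)\overline{f(xg)}\,dx\,dm_i(g)=\la\pi(h)f,f\ra .$$
The functions of $h$ on the left are uniformly bounded sums of diagonal coefficients of $\mathcal R$.
\end{proof}

\subsection{Poincar\'e series}

Keep $S$ and $w$. Let $\mathcal Q\subset L^2([M])$ be the closed span of those $P_{\Phi,f'}$, $f'\in\sigma$, which are fixed by $M(\mathcal O_v)$ for all $v\notin S\cup\{w\}$.

\begin{lem}
The representation $\Ind_{H(F_S)}^{M(F_S)}\sigma_S$ is weakly contained in $\mathcal Q$.
\end{lem}

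\begin{proof}
We follow [SV] 16.3. Let $f'\neq0$ be a pure tensor fixed by $H(F_v)\cap M(\mathcal O_v)$ for $v\notin S$. Putting $k(z)=\int\Phi_1(zg)\overline{\Phi_2(g)}\,dg$, we have the absolutely convergent expression
$$\la P_{\Phi_1,f'},P_{\Phi_2,f'}\ra=\int_{[H]}\int_{[H]}\sum_{\gamma\in M(F)}k(y^{-1}\gamma x)f'(y)\overline{f'(x)}\,dx\,dy .$$
Outside $S\cup\{w\}$, take for $\Phi_1$ and $\Phi_2$ the characteristic function of $M(\mathcal O_v)$. At $w$, take the characteristic function of the group $C_i$ generated by $H(F_w)\cap M(\mathcal O_w)$ and the $i$-th principal congruence subgroup. Divide by the volume of $C_i$ and let $i\to\infty$. By dominated convergence only the terms with $\gamma\in H(F)$ remain. Up to a positive constant, the limit is
$$\int_{H(F_S)}k_S(h)\,\la\sigma(h)^{-1}f',f'\ra\,dh .$$
This is the scalar product of the vectors attached by 1.5(2) to $\Phi_{1,S}$ and $\Phi_{2,S}$. Such vectors span a dense subspace of the induced representation, and both constructions commute with right translation by $M(F_S)$.
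\end{proof}

\section{Fourier coefficients and generic representations}

\subsection{An auxiliary group}

Fix $n\geq2$ and $\alpha,\beta\in F^\times$. We define a space $X$ of dimension $2n$, and its models of type $(\alpha',\beta')$, for $\alpha',\beta'\in F^\times$.

$\bullet$ If $n$ is odd, $X$ is the Hermitian space $\la\alpha\ra\oplus\la\beta\ra\oplus\Hy^{n-1}$, and $\mu=1$. A model is a decomposition $X=\Hy^p\oplus\la\alpha'\ra\oplus Y$ with $Y=\la\beta'\ra\oplus\Hy^q$. Let $(N,\psi_N)$ be the unipotent group and the character of the Bessel model of this pair, and put $\theta=1$.

$\bullet$ If $n$ is even, $X$ is the skew-Hermitian space $\Hy^n$, and $\mu$ is a Hecke character of $E$ extending $\omega_{E/F}$. A model is a decomposition $X=\Hy^{p+1}\oplus Y$ with $Y=\Hy^{q+1}$ and $p,q\geq-1$. Let $(N,\psi_N)$ be the data of the Fourier--Jacobi model. Characters of the unipotent radical of a Siegel parabolic subgroup correspond, through $\psi$, to Hermitian forms on the Lagrangian that it preserves. Let $\theta$ run over the theta series of the Weil representation attached to $\mu$ whose Fourier coefficients are supported on the forms $\alpha'x\bar x$, with $x$ a linear form. On $U(Y)$ we use the Whittaker character whose restriction to the Siegel radical is a form $\beta'x\bar x$.

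The dimension of a model is that of $Y$. For a cusp form $f$ on $[U(X)]$, put
$$D(f)(h)=\int_{[N]}f(uh)\,\overline{\psi_N(u)\theta(uh)}\,du .$$
This is a rapidly decreasing function on $[U(Y)]$.

Let $v$ be non-split. Suppose that $\Pi_v$ has parameter $\varphi\otimes\mu$, that $\tau_v$ has parameter $\varphi'$, and that $\bar\tau_v$ is a generic representation of $U(Y_v)$. By 1.3(2) and (3), there are constants $\kappa_4,\kappa_5\in F^\times$, depending only on the parity of $n$, such that the multiplicity of $(\Pi_v,\tau_v)$ is non-zero if and only if
$$\eta(\Pi_v)=\chi(\varphi,\varphi')\,\eta_{\kappa_4\alpha'},\qquad\chi(\varphi',\varphi)=\eta_{\kappa_5\alpha'\beta'} .\eqno(1)$$
When the second equation holds, the first defines the label of a representation of $U(X_v)$. The equations do not change if we add to $\varphi'$ a term $\xi\oplus\xi^*$ with $\xi\neq\xi^*$.

We shall use one direction of the global Gan--Gross--Prasad theorem ([BPC] 1.3 for Bessel periods, [BLX] for Fourier--Jacobi periods).

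(2) Let $\Pi$ and $\tau$ be cuspidal, with generic parameters $\varphi\otimes\mu$ and $\varphi_0$. If some $D(f)$, $f\in\Pi$, is not orthogonal to $\bar\tau$, then the complete $L$-function satisfies $L(1/2,\varphi\times\varphi_0)\neq0$.

Paragraphs 2.2 to 2.5 prove the following proposition.

\begin{prop}
Let $\Pi$ be a cuspidal representation of $U(X)$ with generic parameter $\varphi\otimes\mu$. Suppose that, at every non-split place, some tempered parameter of dimension $n$ satisfies (1) for the type $(\alpha,\beta)$. Then there are $\alpha',\beta'\in F^\times$, with $\alpha'\beta'/\alpha\beta$ a norm from $E$, and a generic parameter $\varphi_0$ of dimension $j\leq n$, $j\equiv n\bmod 2$, such that:

(i) $L(1/2,\varphi\times\varphi_0)\neq0$;

(ii) at every non-split place, $\varphi_{0,v}$ satisfies (1) for the type $(\alpha',\beta')$.
\end{prop}

Call a model admissible if $\alpha'\beta'/\alpha\beta$ is a norm and some $D(f)$, $f\in\Pi$, has a non-zero Whittaker coefficient.

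\subsection{A first non-zero coefficient}

If $n$ is odd, write $X=X^+\oplus X_0\oplus X^-$, where $X_0=\la\alpha\ra\oplus\la\beta\ra$ and $X^\pm$ are totally isotropic. If $n$ is even, choose a Lagrangian $X^+\oplus X_0$ with $\dim X_0=2$, and a Hermitian form $T$ on it, with radical $X^+$, for which $X_0\simeq\la\alpha\ra\oplus\la\beta\ra$. In both cases $X_0$ is a Hermitian plane and $\dim X^+$ is even.

Let $C\subset U(X)$ be the pointwise stabilizer of $X^+\oplus X_0$. Let $\psi_C$ be the trivial character of $[C]$ if $n$ is odd, and the character defined by $T$ if $n$ is even. Put
$$f_C(g)=\int_{[C]}f(cg)\overline{\psi_C(c)}\,dc .$$

We record one case of the expansion of Piatetski-Shapiro and Shalika [S].

(1) Let $n$ be even. If some $f\in\Pi$ has a non-zero Siegel coefficient at a form $\alpha'x\bar x$ of rank one, then there is an admissible model of dimension $0$.

Indeed, this coefficient is a cuspidal function on the mirabolic subgroup fixing $x$, so it has a non-zero Whittaker coefficient. The latter is $D(f)$ for $Y=0$, and we take $\beta'=\alpha\beta/\alpha'$.

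\begin{lem}
Either $f_C\neq0$ for some $f\in\Pi$, or there is an admissible model of dimension $0$.
\end{lem}

\begin{proof}
Consider the largest model of type $(\alpha,\beta)$. Thus $Y=\la\alpha\ra^\perp$ if $n$ is odd, and $Y=X$ if $n$ is even. Let $\omega$ be the Weil representation, or the trivial one if $n$ is odd. We first show that this model is admissible.

Let $S$ be a finite set of non-split places, containing the real ones, such that all data are unramified at the other non-split places. For $v\in S$, add terms $\xi\oplus\xi^*$ to the parameter given by the hypothesis. We obtain a generic tempered representation $\rho_v^0$ of $U(Y_v)$ with a non-zero invariant sesquilinear pairing with $\Pi_v\otimes\bar\omega_v$. Let $\mathcal H_v$ be the Hecke algebra of $U(Y_v)$. At a real place this means the algebra of $K$-finite distributions supported on a maximal compact subgroup $K$. We claim:

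(2) some $t_v\in\mathcal H_v$ acts non-trivially on $\rho_v^0$ and kills every non-generic representation of the form 1.2(3).

Let $e$ be the idempotent of a compact open subgroup, or of a $K$-type, with $e\rho_v^0\neq0$. The algebra $\mathcal A=e\mathcal H_ve$ is finite over a noetherian central subalgebra $\mathcal Z$, which comes from the Bernstein centre or from the centre of the enveloping algebra. The representations to be killed, other than those killed by $e$, lie in finitely many families $I(\nu)$ with $\rho_0$ non-generic. Let $\mathcal M$ be the sum of the modules $eI(\nu)$ over these families, with $\nu$ an indeterminate. It is finite over $\mathcal Z$, so $\mathcal A/\mathrm{Ann}(\mathcal M)$ embeds in a power of $\mathcal M$. If $\mathrm{Ann}(\mathcal M)$ killed $e\rho^0_v$, then $e\rho_v^0$ would be a subquotient of $\mathcal M$. By the Artin--Rees lemma it would be a subquotient of $\mathcal M/\mathfrak m^k\mathcal M$, for a maximal ideal $\mathfrak m$ of $\mathcal Z$, and hence of some specialization $eI(\nu)$. But these $I(\nu)$ have no generic subquotient. This proves (2).

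Choose also a finite split place $v_0$, a supercuspidal representation $\rho_{v_0}^0$, and an element $t_{v_0}$ in its Bernstein component which does not kill it. The pairing with $\Pi_{v_0}\otimes\bar\omega_{v_0}$ exists by [JPSS]. Let $t$ be the product of the $t_v$ over $S\cup\{v_0\}$. There is a vector $x\in\Pi\otimes\bar\omega$, unramified at the non-split places outside $S$, such that $tx\neq0$.

View $tx$ as a non-zero automorphic function on $U(X)$ if $n$ is odd, and on the product of $U(X)$ and its Jacobi group if $n$ is even. Let $\Sigma$ be the set of finite split places other than $v_0$. For these groups, the adelic points supported in $\Sigma$ have dense image in the automorphic quotient. This follows from strong approximation for $SU(X)$ and the Heisenberg group, and from the fact that a character of $[U(1)]$ which is trivial at all places of $\Sigma$ is trivial. Translation by such points commutes with $t$. We may therefore assume that $tx$ does not vanish at the identity.

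Its restriction to $[U(Y)]$ is a finite sum of functions $D(f)$. It is non-zero, and cuspidal because of $t_{v_0}$. Let $\rho$ be an irreducible cuspidal representation to which it is not orthogonal. Then $\rho(t)\neq0$. So $\rho_{v_0}$ is supercuspidal and $\rho$ has a generic parameter. By (2), $\rho_v$ is generic for $v\in S$. At the other non-split places it is unramified, hence generic. By 1.2(4) and (5), the model is admissible.

If $n$ is odd, $C$ lies in the maximal unipotent subgroup of $U(Y)$ and the Whittaker character is trivial on it. So some $f_C$ is non-zero. If $n$ is even, some $f\bar\theta$ has a non-zero Siegel coefficient at a form $\beta x\bar x$ with $x\neq 0$. So $f$ has a non-zero coefficient at a form $\beta x\bar x+\alpha y\bar y$. If $x$ and $y$ are independent, this form is conjugate to $T$. Otherwise it has rank one, since $f$ is cuspidal, and (1) applies.
\end{proof}

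\subsection{Expansion along two chains}

Let $R=GL(X^+)\ltimes\Hom(X_0,X^+)$, acting on $X^+\oplus X_0$. It is the quotient by $C$ of a subgroup of $U(X)$ which fixes $\psi_C$. We regard the right translates of $f_C$ as functions on $[R]$, lifting $R$ to the Levi factor when $n$ is even. For a non-zero subspace $Z\subset X^+$, put $U_Z=1+\Hom((X^+\oplus X_0)/Z,Z)\subset R$. Then:

(1) the integral of $f_C$ over $[U_Z]$ is zero.

Indeed, the inverse image of $U_Z$ contains the unipotent radical of the stabilizer of $Z$ in $U(X)$, and the character is trivial on this radical.

We use bases $u_0,\dots,u_p,w_0,\dots,w_q$ of $X^+\oplus X_0$, with $p\geq q$, in which $(u_0,w_0)$ is a basis of $X_0$ and the other vectors form a basis of $X^+$. For $g\in R$, let $g_{x,y}$ be the coefficient of $x$ in $(g-1)y$. It vanishes if $x$ is $u_0$ or $w_0$. Put
$$\ell(g)=\sum_{i=1}^pg_{u_i,u_{i-1}}+\sum_{j=1}^qg_{w_j,w_{j-1}} .$$
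For a real number $t\geq0$, give $u_i$ height $i+t$ and $w_j$ height $j$. The degree of the position $(x,y)$ is the height of $x$ minus that of $y$. Let $N_t$ be the group of $g\in R$ such that $g-1$ is supported in degrees $\geq1$. Then $\psi_E\circ\ell$ is a character of $[N_t]$. Let $f_t$ be the corresponding Fourier coefficient of $f_C$.

\begin{lem}
Suppose that $f_C\neq0$ for some $f\in\Pi$. Then there is such a basis, with $u_0$ and $w_0$ orthogonal in the Hermitian plane $X_0$, for which $f_0\neq0$ for some $f\in\Pi$.
\end{lem}

\begin{proof}
Put $Z_0=X^+\oplus X_0$ and $Z_1=X^+$. We construct a flag $Z_0\supset Z_1\supset\dots\supset Z_{k+1}$, and injections $\iota_i:Z_i/Z_{i+1}\to Z_{i-1}/Z_i$ for $1\leq i\leq k$, with the following property. On the group of those $g$ which satisfy $(g-1)Z_{i-1}\subset Z_i$ for $i\leq k$ and $g=1$ on $Z_k$, the coefficient of $f_C$ for the character $\psi_E(\sum_i\tr(\iota_i\circ(g-1)))$ is non-zero.

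For $k=0$ this is the hypothesis. Given the data for $k$, with $Z_{k+1}\neq0$, choose a splitting of the flag. The group $\Hom(Z_k/Z_{k+1},Z_{k+1})$ then normalizes the previous group and fixes its character. Expand the coefficient along it. The characters are indexed by the linear maps $Z_{k+1}\to Z_k/Z_{k+1}$, and the zero map contributes nothing by (1). A map which contributes defines $Z_{k+2}$, as its kernel, and $\iota_{k+1}$.

The process ends when $Z_{k+1}=0$. The graded pieces have dimensions $2,\dots,2,1,\dots,1$. Let $q$ be the index of the last piece of dimension $2$, and $p$ that of the last piece. If $p>q$, the last piece is sent by the $\iota_i$ onto a line of $X_0$, and we choose $u_0$ on this line. If $p=q$, we choose $u_0$ anisotropic. Any completion to a basis $(u_0,w_0)$ of $X_0$ lifts, through the $\iota_i$, to a basis for which our coefficient is $f_0$. If $u_0$ is anisotropic, we take $w_0$ orthogonal to it, and the lemma is proved.

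Suppose that $u_0$ is isotropic, and take $w_0$ isotropic too. Extend the heights for $t=0$ to a grading of $X$, by giving dual vectors opposite heights. If $n$ is even, we first add $1/2$ to all heights. Then $f_0$ is the integral of $f$ over the whole unipotent group of positive degree, against a character given by a nilpotent element of degree $-1$. It is thus a degenerate Whittaker coefficient in the sense of [GGS]. The nilpotent element has two Jordan chains of length $n$, which span complementary Lagrangians. One of them starts with $u_p,\dots,u_0$ and continues through vectors dual to the $w_j$. The element is therefore regular in a Siegel Levi subgroup, and its rational orbit does not depend on $(p,q)$.

By the global comparison theorem of [GGS], if a degenerate Whittaker coefficient is non-zero on $\Pi$, then so is the coefficient attached to an $\mathfrak{sl}_2$-triple through the same rational orbit. The latter is $f_0$ for $p=q$, a case which exists because $\dim X^+$ is even. When $p=q$, the group $N_0$ and its character are unchanged if the same matrix of $GL(2,E)$ is applied to all pairs $(u_i,w_i)$. So we may take $u_0$ and $w_0$ orthogonal.
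\end{proof}

\subsection{Exchange of roots}

\begin{lem}
There is an admissible model of dimension at most $n$.
\end{lem}

\begin{proof}
By lemmas 2.2 and 2.3, we may assume that $f_0\neq0$ for a basis with $u_0\perp w_0$. We show:

(1) for an integer $s$ with $0\leq s<q$, if $f_s\neq0$ then $f_{s+1}\neq0$.

Put $t=s+1/2$. The positions of degree $1/2$ define two abelian groups. The first, $B_1$, has coordinates $a_i$ at $(u_i,w_{i+s})$ for $1\leq i\leq q-s$. The second, $B_2$, has coordinates $b_i$ at $(w_{i+s+1},u_i)$ for $0\leq i<q-s$. These positions exist because $q\leq p$. Both groups normalize $N_t$ and fix its character, and
$$N_s=N_tB_2,\qquad N_{s+1}=N_tB_1 .$$
Commutators of $B_1$ with $B_2$ lie in $N_t$, and $\ell$ takes on them the value
$$\sum_{i=1}^{q-s}a_ib_{i-1}-\sum_{i=1}^{q-s-1}a_ib_i .$$
This pairing is perfect. Hence the Fourier coefficients of $f_t$ along $[B_1]$ are the left translates of $f_{s+1}$ by the elements of $B_2(F)$. If $f_{s+1}=0$, then $f_t=0$, and so $f_s=0$. This proves (1).

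Thus $f_q\neq0$. The group $N_q$ consists of the two triangular groups on the $u_i$ and on the $w_j$, together with all positions $(u_i,w_j)$ with $i\geq1$. Let $\alpha'$ and $\beta'$ be the norms of $u_0$ and $w_0$ in $X_0$. Then $\alpha'\beta'/\alpha\beta$ is a norm. Let $Y$ be spanned by the $w_j$ and the dual vectors. Its dimension is $2q+1$ or $2q+2$, according as $n$ is odd or even, and this is at most $n$. We obtain a model of type $(\alpha',\beta')$. Let $N_Y$ be the maximal unipotent subgroup of $U(Y)$.

If $n$ is odd, the inverse image of $N_q$ is $NN_Y$, and $f_q$ is the Whittaker coefficient of $D(f)$. If $n$ is even, $NN_Y$ is the product of this inverse image and the group $B$ supported at the positions $(u_0,w_j)$. The Weil representation $\omega$ is realized on the Schwartz functions $\phi$ on $B(\A)$. Unfolding the theta series, the Whittaker coefficient of $D(f)$ at $h$ becomes
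$$\int_{B(\A)}f_q(bh)\,\overline{(\omega(bh)\phi)(0)}\,db .\eqno(2)$$
It is non-zero for a suitable translate of $f$ and a suitable $\phi$. In both cases the model is admissible.
\end{proof}

\subsection{Proof of proposition 2.1}

Choose an admissible model of minimal dimension $j$. By lemma 2.4, $j\leq n$. It suffices to prove:

(1) some $D(f)$ is not orthogonal to a globally generic cuspidal representation $\rho$ of $U(Y)$.

Indeed, let $\varphi_0$ be the parameter of $\bar\rho$. Then (i) is 2.1(2), and (ii) holds because the local multiplicities are non-zero.

Assertion (1) is clear if $j\leq1$. Otherwise, after a conjugation, the model comes from a basis as in 2.4. Decompose $L^2([U(Y)])$ according to cuspidal data. A cuspidal datum involves a decomposition $Y=Z\oplus Y_0\oplus Z^-$, with $Z$ totally isotropic, and a cuspidal representation $\rho_0$ of $U(Y_0)$. If the $\rho_0$-isotypic space has no non-zero Whittaker coefficient, neither have the associated pseudo-Eisenstein series. Since the model is admissible, some $D(f)$ has a non-zero component for a datum in which $\rho_0$ is globally generic. We must show that $Z=0$.

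Suppose $Z\neq0$. We may take $Z$ spanned by $w_{r+1},\dots,w_q$. The constant term of some $D(f)$ along the stabilizer of $Z$ is not orthogonal to $\rho_0$ on $[U(Y_0)]$. By 1.2(5), it has a non-zero Whittaker coefficient on $U(Y_0)$. If $n$ is even, we unfold the theta series as in 2.4(2). If moreover $Y_0=0$, we find that $f$ has a non-zero Siegel coefficient of rank one, and 2.2(1) contradicts minimality.

So let $r\geq0$. Let $N'\subset R$ be the group supported at the positions $(x,w_k)$, where $0\leq k\leq r$ and $x$ is either $u_i$ with $i\geq1$ or $w_i$ with $i>k$. The non-zero coefficient just found contains, as an inner integral, the coefficient $f'$ of $f_C$ along $[N']$ for the character $\psi_E(\sum_{k=1}^rg_{w_k,w_{k-1}})$. Hence $f'\neq0$.

Let $X'$ be spanned by $u_1,\dots,u_p,w_{r+1},\dots,w_q$. The mirabolic group $GL(X')\ltimes\Hom(Eu_0,X')$ normalizes $N'$ and fixes its character. By 2.3(1), $f'$ is cuspidal on this group, so it has a non-zero Whittaker coefficient ([S]). That coefficient is $f_r$ for a basis in which $(p,q)$ is replaced by $(p+q-r,r)$. By the end of the proof of lemma 2.4, there is an admissible model of dimension $\dim Y_0<j$. This contradiction proves (1). \qed

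\subsection{The sum of two parameters}

We return to the spaces $W\subset V'\subset V$ of 1.4. Let $\rho_+$ and $\rho_-$ be cuspidal representations of $L$ and $M$, with generic parameters $\varphi_+$ and $\varphi_-$, which are linked at every non-split place.

\begin{lem}
There are $\lambda'_1,\lambda'_2\in F^\times$ and a generic parameter $\varphi_0$ of dimension $j\leq n$, $j\equiv n\bmod2$, such that
$$L(1/2,\varphi_+\times\varphi_0)\,L(1/2,\varphi_-\times\varphi_0)\neq0,$$
and such that, at every non-split place, $\varphi_{0,v}$ satisfies 1.4(1) with $\lambda'_1,\lambda_2'$ in place of $\lambda_1,\lambda_2$.
\end{lem}

\begin{proof}
The parameters $\varphi_\pm$ may have common summands. There are infinitely many characters $\zeta$ of $\A_E^\times/E^\times\A^\times\simeq[U(1)]$ which are trivial at all non-split places, since the quotient of $[U(1)]$ by the compact group $\prod_{v\text{ non-split}}U(1)(F_v)$ is infinite. Twist by $\zeta$ those summands of $\varphi_-$ which occur in $\varphi_+$, and let $\varphi$ be the sum of the result and of $\varphi_+$. For all but finitely many $\zeta$, the summands of $\varphi$ are distinct. Then $\varphi\otimes\mu$ is a generic parameter of dimension $2n$. Every summand of $\varphi_+$ or $\varphi_-$ is a summand of $\varphi$, and $\varphi_v=\varphi_{+,v}\oplus\varphi_{-,v}$ at the non-split places.

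Put $\alpha=\lambda_1$ and $\beta=\lambda_2\kappa_3/\kappa_5$. At a non-split place choose a tempered $\varphi'_v$ satisfying 1.4(1). It satisfies the second equation of 2.1(1) for the type $(\alpha,\beta)$. The first equation defines a representation $\Pi_v$ of $U(X_v)$. By 1.4(1), the pull-backs of $\eta(\Pi_v)$ to $A_{\varphi_{+,v}}$ and $A_{\varphi_{-,v}}$ are
$$\eta(\rho_{+,v})\,\eta_{\kappa_1\kappa_4}\qquad\text{and}\qquad\eta(\rho_{-,v})\,\eta_{\kappa_2\kappa_4\lambda_1\lambda_2} .\eqno(1)$$
These characters are trivial for almost all $v$. Their product over $v$ is trivial on each summand of $\varphi$, by 1.2(1) for $\rho_\pm$ and the product formula for $\omega_{E/F}$. At split places $\Pi_v$ is determined by the parameter. By 1.2(1), $\Pi=\otimes\Pi_v$ is cuspidal.

Proposition 2.1 now gives $\alpha'$, $\beta'$ and $\varphi_0$. The factors of $L(s,\varphi\times\varphi_0)$ are holomorphic at $1/2$, so none of them vanishes there. This proves the first assertion. Put $\lambda'_1=\alpha'$ and $\lambda'_2=\lambda_1\lambda_2/\alpha'$. Comparing (1) with the first equation of 2.1(1) for $\varphi_{0,v}$ gives the first two equations of 1.4(1). The third is the second equation of 2.1(1), because $\eta_{\kappa_5\alpha'\beta'}=\eta_{\kappa_3\lambda'_1\lambda'_2}$.
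\end{proof}

\subsection{Periods in codimension two}

\begin{prop}
Under the hypotheses of 2.6, the period of $\rho_+$ and $\rho_-$ over $[M]$ is non-zero.
\end{prop}

\begin{proof}
Take the data of lemma 2.6 and put $s=(n-j)/2$. Choose unitary Hecke characters $\xi_1,\dots,\xi_s$ of $E$ such that the $\xi_k$ and $\xi_k^*$ are pairwise distinct on the ideles of norm one. For $t\in\mathbb R^s$, let $\varphi'_t$ be the sum of $\varphi_0$ and of the characters $\xi_k|.|^{it_k}$ and $\xi_k^*|.|^{-it_k}$. Outside a set of $t$ of measure zero, we have $L(1/2,\varphi_\pm\times\varphi'_t)\neq0$, and none of these characters is conjugate self-dual at any non-split place. Then $\varphi'_{t,v}$ satisfies 1.4(1) for $\lambda_1',\lambda_2'$. Fix such a $t$.

We apply the Gan--Gross--Prasad theorem for Eisenstein series ([BPC] 1.2, which is [BPCZ] when $s=0$), after scaling the forms. It gives the following. If $L(1/2,\varphi_+\times\varphi'_t)\neq0$, there are Hermitian spaces $V_1=V'_1\oplus\la\lambda'_1\ra$, a cuspidal representation of $U(V_1)$ with parameter $\varphi_+$, and Eisenstein series on $U(V'_1)$, induced from the $\xi_k|.|^{it_k}$ and a cuspidal $\tau_0$ with parameter $\varphi_0$, whose bilinear period is non-zero. Since one factor is cuspidal, the regularized period of [BPC] is the ordinary convergent integral.

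The local multiplicities of this pair are non-zero, so its labels are those of 1.3(2). By the first equation of 1.4(1), the Hasse principle for Hermitian spaces and multiplicity one, $V_1\simeq V$ and the cuspidal representation is $\rho_+$. The same argument for $(\varphi'_t,\varphi_-)$ gives Eisenstein series on $U(W\oplus\la\lambda'_2\ra)$ with a non-zero bilinear period against $\rho_-$. By the third equation of 1.4(1), the two Eisenstein representations have the same labels everywhere. So they live on the same space and come from the same $\tau_0$. By Witt's theorem we may assume $W\subset V'_1\subset V$.

Consider two invariant spaces of rapidly decreasing functions on $[U(V'_1)]$: the restrictions of the forms of $\rho_+$, and the Poincar\'e series of $\rho_-$. Neither is orthogonal to the complex conjugates of our Eisenstein series at $t$. If $s=0$, they are not orthogonal to each other, by 1.2(5). If $s>0$, the pairings are analytic in $t$, so they remain non-zero on a small neighbourhood $\Omega$ of $t$. Wave packets over $\Omega$ span a direct integral in $L^2([U(V_1')])$. By the theorem of Jacquet and Shalika on isobaric sums, and multiplicity one for $\tau_0$, this integral is multiplicity free and disjoint from its orthogonal complement. The closures of both spaces therefore contain it. In either case the two spaces are not orthogonal, which is the assertion by 1.1.
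\end{proof}

{\bf Remark.} When $V$ is anisotropic, the hypothesis is also necessary. A non-zero period gives an automorphic representation $\tau$ of $L'$ with $m(\rho_{+,v},\tau_v)\,m(\tau_v,\rho_{-,v})\neq0$. Replace $\tau_v$ by its standard module, and deform this to an irreducible tempered representation using 1.3(1).

\section{Proof of the theorem}

Let $H\subset U(W)\subset U(V)\subset G$, $\pi$ and $\sigma$ be as in the introduction.

\begin{thm}
Assume (H1), (H2) and (H3).

(i) If $\mathcal P_v\neq0$ at every place $v$ which does not split in $E$, then $\mathcal P\neq0$.

(ii) Suppose that $H(F_v)$ is compact at these places. Then $\mathcal P\neq0$ if and only if $\sigma_v$ occurs in $\pi_v$ at each of them.
\end{thm}

\begin{proof}
We may assume $H\neq\{1\}$. If $V$ is anisotropic, enlarge $W$ so that it has codimension $2$. If $V$ is isotropic, first replace $V$ by a non-degenerate hyperplane, then enlarge $W$ to codimension $2$ in it. By (H1), $W$ has then strictly increased. Hypotheses (H2) and (H3) are preserved, the latter because automorphic characters factor through the determinant on $U(V)$. We use the notation of 1.4. Fix a finite split place $v_0$. Choose $S$ and $w$ as in 1.7, with $v_0\in S$ and with $S$ so large that 1.4(2) holds outside it.

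For each $v\in S$ we choose irreducible tempered representations $\rho^0_{+,v}$ and $\rho^0_{-,v}$, weakly contained in $\pi_v|_L$ and in $\Ind_H^M\sigma_v$ respectively. At the non-split places we take them linked, by lemma 1.5.

In the isotropic case we can moreover take them supercuspidal at $v_0$. Indeed, by the theory of the Kirillov model, an irreducible tempered representation of $GL(d)$ restricts to $GL(d-1)$, and induces to $GL(d+1)$, as the unitary Gelfand--Graev representation. This weakly contains every unitary supercuspidal representation. We apply this to the step by which $V$ was reduced, and to the last step by which $W$ was enlarged.

By lemmas 1.7 and 1.8, $\rho^0_{+,S}$ is weakly contained in $\mathcal R$, and $\rho^0_{-,S}$ in $\mathcal Q$. They are weakly contained in the cuspidal parts of these spaces. In the anisotropic case this is the whole space. In the isotropic case we project to the supercuspidal Bernstein component at $v_0$. So there are sequences of cuspidal representations $\rho^{(i)}_+$ of $L$ and $\rho^{(i)}_-$ of $M$ such that:

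$\bullet$ $\rho_+^{(i)}$ is not orthogonal to $\mathcal R$, and $\rho_-^{(i)}$ is not orthogonal to $\mathcal Q$;

$\bullet$ $\rho^{(i)}_\pm$ is unramified outside $S\cup\{w\}$;

$\bullet$ $\rho^{(i)}_{\pm,v}$ converges to $\rho^0_{\pm,v}$ for $v\in S$.

Generic representations form an open subset of the unitary dual of $GL(d,F_{v_0})$ ([T]). So, for large $i$, the $\rho_\pm^{(i)}$ have generic parameters, by 1.2(2). They are then linked at the non-split places of $S$, by lemma 1.6, and at the other non-split places, by 1.4(2). No condition is needed at $w$, which is split. Fix such an $i$ and write $\rho_\pm=\rho_\pm^{(i)}$.

By proposition 2.7, the Poincar\'e series of $\rho_-$ on $[L]$ are not orthogonal to $\rho_+$. Neither are the restrictions to $[L]$ of the forms of $\pi$. By 1.2(5), these two spaces are not orthogonal. This means that the restrictions to $[M]$ of the forms of $\pi$ are not orthogonal to $\rho_-$. Neither are the Poincar\'e series of $\sigma$ on $[M]$. A second application of 1.2(5) gives $\mathcal P\neq0$, which proves (i).

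If $H(F_v)$ is compact, then $\mathcal P_v\neq0$ exactly when $\sigma_v$ occurs in $\pi_v$, by the orthogonality relations. This condition is necessary for $\mathcal P\neq0$, since $\mathcal P$ is $H(F_v)$-invariant. So (ii) follows from (i).
\end{proof}

\section*{Bibliography}

\setlength{\parindent}{0pt}\setlength{\parskip}{3pt}

[AGIKMS] H. Atobe, W. T. Gan, A. Ichino, T. Kaletha, A. M\'inguez, S. W. Shin: {\it Local intertwining relations and co-tempered $A$-parameters of classical groups}, arXiv:2410.13504

[B] J. Bernstein: {\it On the support of Plancherel measure}, J. Geom. Phys. 5 (1988)

[BP1] R. Beuzart-Plessis: {\it Endoscopie et conjecture locale raffin\'ee de Gan--Gross--Prasad pour les groupes unitaires}, Compositio Math. 151 (2015)

[BP2] R. Beuzart-Plessis: {\it A local trace formula for the Gan--Gross--Prasad conjecture for unitary groups: the archimedean case}, Ast\'erisque 418 (2020)

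[BPC] R. Beuzart-Plessis, P.-H. Chaudouard: {\it The global Gan--Gross--Prasad conjecture for unitary groups. II. From Eisenstein series to Bessel periods}, arXiv:2302.12331

[BPCZ] R. Beuzart-Plessis, P.-H. Chaudouard, M. Zydor: {\it The global Gan--Gross--Prasad conjecture for unitary groups: the endoscopic case}, Publ. Math. IHES 135 (2022)

[BPLZZ] R. Beuzart-Plessis, Y. Liu, W. Zhang, X. Zhu: {\it Isolation of the cuspidal spectrum, with application to the Gan--Gross--Prasad conjecture}, Ann. of Math. 194 (2021)

[BLX] P. Boisseau, W. Lu, H. Xue: {\it The global Gan--Gross--Prasad conjecture for Fourier--Jacobi periods on unitary groups III: Proof of the main theorems}, arXiv:2601.01738

[BS] M. Burger, P. Sarnak: {\it Ramanujan duals II}, Invent. Math. 106 (1991)

[C] C. Chen: {\it Multiplicity formula for induced representations: Bessel and Fourier--Jacobi models over Archimedean local fields}, arXiv:2308.02912

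[CJLZ] C. Chen, D. Jiang, D. Liu, L. Zhang: {\it Arithmetic branching law and generic $L$-packets}, arXiv:2309.12430

[CHH] M. Cowling, U. Haagerup, R. Howe: {\it Almost $L^2$ matrix coefficients}, J. reine angew. Math. 387 (1988)

[GGP] W. T. Gan, B. Gross, D. Prasad: {\it Symplectic local root numbers, central critical $L$-values, and restriction problems in the representation theory of classical groups}, Ast\'erisque 346 (2012)

[GI] W. T. Gan, A. Ichino: {\it The Gross--Prasad conjecture and local theta correspondence}, Invent. Math. 206 (2016)

[GRS] D. Ginzburg, S. Rallis, D. Soudry: {\it The descent map from automorphic representations of $GL(n)$ to classical groups}, World Scientific (2011)

[GGS] R. Gomez, D. Gourevitch, S. Sahi: {\it Generalized and degenerate Whittaker models}, Compositio Math. 153 (2017)

[HD] C. Halleck-Dub\'e: {\it The weighted fundamental lemma for non-split groups}, arXiv:2611.26750

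[II] A. Ichino, T. Ikeda: {\it On the periods of automorphic forms on special orthogonal groups and the Gross--Prasad conjecture}, Geom. Funct. Anal. 19 (2010)

[ILM] A. Ichino, E. Lapid, Z. Mao: {\it On the formal degrees of square-integrable representations of odd special orthogonal and metaplectic groups}, Duke Math. J. 166 (2017)

[JPSS] H. Jacquet, I. Piatetski-Shapiro, J. Shalika: {\it Rankin--Selberg convolutions}, Amer. J. Math. 105 (1983)

[JN] S. Jana, R. Nunes: {\it Spectral reciprocity for $GL(n)$ and simultaneous non-vanishing of central $L$-values}, arXiv:2111.02297

[JZ] D. Jiang, L. Zhang: {\it On the non-vanishing of the central value of certain $L$-functions: unitary groups}, J. Eur. Math. Soc. 22 (2020)

[KMSW] T. Kaletha, A. M\'inguez, S. W. Shin, P.-J. White: {\it Endoscopic classification of representations: inner forms of unitary groups}, arXiv:1409.3731

[Mi] X. Miao: {\it Spectral reciprocity for the product of Rankin--Selberg $L$-functions}, arXiv:2110.11529

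[M] C. M\oe glin: {\it Classification et changement de base pour les s\'eries discr\`etes des groupes unitaires $p$-adiques}, Pacific J. Math. 233 (2007)

[MW] C. M\oe glin, J.-L. Waldspurger: {\it La conjecture locale de Gross--Prasad pour les groupes sp\'eciaux orthogonaux: le cas g\'en\'eral}, Ast\'erisque 347 (2012)

[Mo] C. P. Mok: {\it Endoscopic classification of representations of quasi-split unitary groups}, Mem. Amer. Math. Soc. 235 (2015)

[MS] W. M\"uller, B. Speh: {\it Absolute convergence of the spectral side of the Arthur trace formula for $GL_n$}, Geom. Funct. Anal. 14 (2004)

[P] D. Prasad: {\it Relating invariant linear form and local epsilon factors via global methods}, Duke Math. J. 138 (2007)

[SV] Y. Sakellaridis, A. Venkatesh: {\it Periods and harmonic analysis on spherical varieties}, Ast\'erisque 396 (2017)

[S] J. Shalika: {\it The multiplicity one theorem for $GL_n$}, Ann. of Math. 100 (1974)

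[T] M. Tadi\'c: {\it Topology of unitary dual of non-archimedean $GL(n)$}, Duke Math. J. 55 (1987)

[X1] H. Xue: {\it Bessel models for real unitary groups: the tempered case}, Duke Math. J. 172 (2023)

[X2] H. Xue: {\it Fourier--Jacobi models for real unitary groups}, J. Funct. Anal. 287 (2024)

[Z] W. Zhang: {\it Fourier transform and the global Gan--Gross--Prasad conjecture for unitary groups}, Ann. of Math. 180 (2014)

\end{document}
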